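\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\def\d{\mathrm d}
\def\i{\mathrm i}
\def\e{\mathrm e}
\def\R{\mathbb R}
\def\m{\mathfrak m}
\def\Sac{\Sigma_{\mathrm{ac}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{expl}{Example}[section]
\newtheorem{rem}{Remark}[section]
\begin{document}

\title[Slowly varying potentials]
{Absolutely continuous spectrum for Schr\"odinger operators with slowly varying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded potential $V$ on the half-line with a square integrable derivative of any
order has absolutely continuous spectrum with essential support $[\limsup V,\infty)$. This answers a
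question of Molchanov, Novitskii and Vainberg. Infinitely many diagonalisation steps, together with a
stabilisation estimate, give the same conclusion under a much weaker condition on the Fourier
transform of $V$, whose weight is optimal. The method behind our counter-examples also disproves the
conjecture of Kiselev, Last and Simon that $L^2$-perturbations preserve the absolutely continuous
spectrum of every background potential.
\end{abstract}
\maketitle

\section{Model problem}
Our object is the Schr\"odinger operator
\begin{equation}\label{eq:H}
  H=-\frac{\d^2}{\d x^2}+V(x)\qquad\text{on } L^2(\R_+)
\end{equation}
with a real, uniformly locally integrable potential and any self-adjoint boundary condition at
$x=0$. Let $\mu$ be its spectral measure and $\mu'$ the density of the absolutely continuous part.
The essential support $\Sac=\{E:\mu'(E)>0\}$ is understood up to Lebesgue null sets and does not
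depend on the boundary condition. We ask whether, for every $n\ge1$,
\begin{equation}\label{eq:MNV}
  V\in L^\infty(\R_+),\quad V^{(n)}\in L^2(\R_+)
  \qquad\Longrightarrow\qquad \Sac=[\limsup_{x\to\infty}V(x),\infty).
\end{equation}

Deift--Killip \cite{DK} proved $\Sac=[0,\infty)$ for $V\in L^2$. The question \eqref{eq:MNV} goes
back to Molchanov--Novitskii--Vainberg \cite{MNV}, whose KdV trace formulae need the additional
decay $V\in L^{n+2}$. Denisov \cite{D1} settled the case $n=1$. Christ--Kiselev \cite{CK} treated all
$n$ for potentials tending to zero, but with $L^p$, $p<2$, in place of $L^2$. To our knowledge
\eqref{eq:MNV} has remained open for $n\ge2$.

We prove \eqref{eq:MNV} for all $n$. The idea comes from the work of Hirosawa--Wirth \cite{HW} on wave
equations with variable speed, see also \cite{Hi}. They use higher derivatives of the coefficient to
run several diagonalisation steps, and where these are not available they compare the coefficient, in
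an integral sense, with a simpler {\em shape function}. This comparison is called
{\em stabilisation}. Here the number of steps will be infinite, and every order gets a shape function
of its own. Our assumptions are the following.
\begin{description}
\item[(A1)] $V=U+Z$ on $\R_+$, where $U:\R\to\R$ is bounded and uniformly continuous and $Z$ belongs
to $\ell^2(L^1)$, that is,
\begin{equation}
  \|Z\|_{\ell^2(L^1)}^2=\sum_l\Big(\int_l^{l+1}|Z(x)|\,\d x\Big)^2<\infty;
\end{equation}
\item[(A2)] on $\R\setminus\{0\}$ the distribution $\widehat U$ is a function, and for {\em every}
$c>0$
\begin{equation}\label{eq:weight}
  \int_{\R\setminus\{0\}}|\widehat U(\xi)|^2\,\e^{-c/|\xi|}\,\d\xi<\infty.
\end{equation}
\end{description}
For decaying potentials we may replace (A2) by
\begin{description}
\item[(A2')] $U(x)\to0$ as $x\to+\infty$, and \eqref{eq:weight} holds for {\em some} $c>0$.
\end{description}
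The space $\ell^2(L^1)$ contains $L^1+L^2$. The hypothesis in \eqref{eq:MNV} corresponds to the
weight $|\xi|^{2n}$, which is far larger than the one in \eqref{eq:weight}.

Put $U^*=\limsup_{x\to+\infty}U(x)$. Our main result, Theorem~\ref{thm:main}, states that (A1)
together with (A2) or (A2') implies
\begin{equation}\label{eq:goal}
  \log\mu'\in L^1_{\mathrm{loc}}\big((U^*,\infty)\big),\qquad \Sac=[U^*,\infty).
\end{equation}
This includes the endpoint $p=2$ of the spectral statement in \cite{CK}. We make no claim about the
almost everywhere asymptotics of solutions, which are obtained there for $p<2$. The method also
improves a local result of Killip \cite{K}. He showed that for $V\in L^3$ the square integrability of
$\widehat V$ near $2k$ gives absolutely continuous spectrum near $k^2$. Theorem~\ref{thm:L4} extends
this to $V\in L^4$.

Section~\ref{sec4} shows that the weights in (A2) and (A2') and the exponent $4$ are optimal. One may
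also ask whether (A2) could be replaced by the mere presence of absolutely continuous spectrum for the
background $U$. Kiselev--Last--Simon \cite{KLS} conjectured that an $L^2$-perturbation never changes
$\Sac$, and for periodic backgrounds this is true by \cite{K}. Theorem~\ref{thm:KLS} shows that it
fails for an almost periodic background, and even with $L^p$, for any $p>1$, in place of $L^2$. We
are not aware of an earlier counter-example.

{\sl Notation:} We write $f\lesssim g$ for $f\le Cg$ with $C$ independent of the variables under
consideration, and $f\approx g$ if $f\lesssim g\lesssim f$. The Fourier transform is
$\widehat f(\xi)=\int\e^{-\i x\xi}f(x)\,\d x$. A bounded function has {\em bandwidth} $\epsilon$ if
its Fourier transform is supported in $[-\epsilon,\epsilon]$. Primes on functions of $x$ and $E$ are
$x$-derivatives, square roots are principal values, and $\|\cdot\|_p$ is the $L^p$-norm.

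\section{Representation of solutions}
We write $-u''+Vu=Eu$ as a system for $(u,u')^T$ and study its fundamental solution,
\begin{equation}\label{eq:sys}
  \mathcal E'(x,E)=\begin{pmatrix}0&1\\V(x)-E&0\end{pmatrix}\mathcal E(x,E),
  \qquad \mathcal E(0,E)=\mathrm I.
\end{equation}
Since $\det\mathcal E=1$, we have $\|\mathcal E^{-1}\|=\|\mathcal E\|\ge1$. To diagonalise
\eqref{eq:sys} modulo a remainder means to solve a Riccati equation modulo a remainder. Let
$\mathbb D$ be an open complex disc with centre $E_0\in\R$. We call a function $m(x,E)$ on
$\R_+\times\mathbb D$ a {\em diagonaliser at $E_0$} if
\begin{description}
\item[(D1)] $E\mapsto m(\cdot,E)$ is holomorphic with values in $W^{1,1}(0,L)$ for every $L>0$;
\item[(D2)] $|m|\lesssim1$ and $\im m\gtrsim1$ on $\R_+\times\mathbb D$;
\item[(D3)] the remainder $r=m'+m^2+E-V$ is bounded in $\ell^2(L^1)$, uniformly in $E\in\mathbb D$.
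\end{description}
We first explain what a diagonaliser is good for and then construct it.

\subsection{What does a diagonaliser give?}
The remainder need not be integrable, so Gronwall's inequality gives no uniform bound for a fixed
energy. We obtain a bound on average.

\begin{lem}\label{lem:crit}
If there is a diagonaliser at $E_0$, then for some compact interval $J$ with centre $E_0$
\begin{equation}\label{eq:logbound}
  \sup_{L>0}\int_J\log\|\mathcal E(L,E)\|\,\d E<\infty.
\end{equation}
\end{lem}

The passage through complex energies, with a bound of size $1/\im E$, follows Denisov \cite{D2}; see
also \cite{K,KS}. Identity \eqref{eq:exact} below plays the role of \cite[Lemma~2.7]{HW}: the growth
caused by the diagonal part is a logarithmic derivative.

\begin{proof}
{\sl Step 1.} Let $E\in\mathbb D$ and $0\le y=\im E\le1$. Put $m_+=m$, $r_+=r$ and
\[
  m_-(x,E)=\overline{m(x,\overline E)},\qquad r_-(x,E)=\overline{r(x,\overline E)},\qquad
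  d=m_+-m_-,\qquad \varrho=|r_+|+|r_-|.
\]
Then $m_\pm'+m_\pm^2+E-V=r_\pm$, and $|d|\approx1$ by (D2). Imaginary parts give
\begin{equation}\label{eq:exact}
  \re m_\pm=-\frac12\big(\log|\im m_\pm|\big)'+\frac{\im r_\pm-y}{2\im m_\pm}.
\end{equation}
The substitution $u=v_++v_-$, $u'=m_+v_++m_-v_-$ turns the equation for $u$ into
\begin{equation}\label{eq:v}
  v_\pm'=m_\pm v_\pm\mp\frac{r_+v_++r_-v_-}{d}.
\end{equation}
We take the solution with $v_+(0)=0$ and $v_-(0)=1$. The function $\im(\overline uu')$ is negative at
$x=0$ and has derivative $-y|u|^2\le0$. Hence $u$ has no zeros and $\im(u'/u)<0$. It follows that
$v_-=u\,(m_+-u'/u)/d$ has no zeros and that
\[
  s=\frac{v_+}{v_-}=-1+\frac{d}{m_+-u'/u}\qquad\text{satisfies}\qquad |s|\lesssim1 .
\]

{\sl Step 2.} By \eqref{eq:v} we have $s'=d\cdot s-(1+s)(r_+s+r_-)/d$, and therefore
$|s|'\le(\re d)|s|+C\varrho$ almost everywhere. Let $\beta=|\im m_+/\im m_-|^{1/2}\approx1$. From
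\eqref{eq:exact} we get $\re d\le-(\log\beta)'-c_0y+C\varrho$ with some $c_0>0$. As $s$ is bounded,
\[
  (\beta|s|)'\le-c_0y\,\beta|s|+C\varrho,\qquad s(0)=0 .
\]
Now fix $L$ and define
\begin{equation}
  F(E)=\int_0^L\frac{r_+s}{d}\,\d x .
\end{equation}
By (D1) this function is holomorphic for $y>0$ and continuous up to $y=0$. With
$\varrho_l=\int_l^{l+1}\varrho\,\d x$, Young's inequality for sequences and (D3) yield
\begin{equation}\label{eq:Fbound}
  |F(E)|\lesssim\int_0^\infty\!\!\int_0^x\e^{-c_0y(x-t)}\varrho(x)\varrho(t)\,\d t\,\d x
  \lesssim\sum_{l\ge j}\e^{-c_0y(l-j)}\varrho_l\varrho_j\lesssim\frac1y
\end{equation}
uniformly in $L$.

{\sl Step 3.} For real $E$ we have $m_-=\overline m$, $r_-=\overline r$ and $d=2\i\im m$. Then
\eqref{eq:exact} gives $\re(m_-+r_-/d)=-\frac12(\log\im m)'$. Since
$v_-'/v_-=m_-+r_-/d+r_+s/d$, we conclude $|v_-(L)|\approx\e^{\re F(E)}$. The solutions $u$ and
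$\overline u$ have uniformly independent initial data by (D2), so that
$\|\mathcal E(L,E)\|\lesssim|u(L)|+|u'(L)|\lesssim|v_-(L)|$. Thus
\begin{equation}\label{eq:real}
  0\le\log\|\mathcal E(L,E)\|\le\re F(E)+C .
\end{equation}
Let $\rho\le1$ be smaller than the radius of $\mathbb D$ and put $g(E)=\rho^2-(E-E_0)^2$. On the upper
semicircle $|E-E_0|=\rho$ we have $|g|=2\rho y$. By Cauchy's theorem and \eqref{eq:Fbound}, the
integral of $gF$ over $[E_0-\rho,E_0+\rho]$ is bounded uniformly in $L$. Since $g\ge0$ there,
\eqref{eq:real} gives the statement for $J=[E_0-\rho/2,E_0+\rho/2]$.
\end{proof}

\begin{rem}
The choices $m=\i\sqrt E$ and $m=\i\sqrt{E-V}$ correspond to the theorems of \cite{DK} and \cite{D1}.
\end{rem}

\subsection{Infinitely many diagonalisation steps}\label{sec22}
In this and the next subsection we assume (A1) and one of (A2), (A2'). Adding the same constant to
$U$ and $E$, we arrange $U^*=0$. We fix $E_0>0$ and set
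\begin{equation}
  \mathbb D=\Big\{|E-E_0|<\frac{E_0}8\Big\},\quad A=\sqrt{4\|U\|_\infty+3E_0},\quad
  \eta=\frac{E_0}{16A^2},\quad \omega=\frac{E_0}{16A}.
\end{equation}
The usual hierarchy of diagonalisers is generated by $m\mapsto\i\sqrt{E-U+m'}$. It loses one
derivative in each step and diverges in general. We make it converge by cutting off the derivative at
frequency $\omega$.

We need a real Schwartz function $\varphi$ of bandwidth $1$ and a number $\sigma>0$ with
\begin{equation}
  \widehat\varphi=1\ \text{ on }[-\sigma,\sigma],\qquad \|\varphi\|_1\le1+\eta .
\end{equation}
We write $\varphi_\epsilon(x)=\epsilon\varphi(\epsilon x)$, and likewise for other kernels. To find
$\varphi$, take real Schwartz functions $\chi$, $\vartheta$ of bandwidth $1$ with $\chi\ge0$,
$\int\chi=1$ and $\widehat\vartheta=1$ near $0$. Then
$\varphi=\chi+\vartheta_\epsilon-\chi*\vartheta_\epsilon$ works for small $\epsilon$, because
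$\|\vartheta_\epsilon-\chi*\vartheta_\epsilon\|_1\to0$. Bernstein's inequality gives
$\|\varphi_\epsilon'\|_1\le2\epsilon$. The negative part of $\varphi$ has integral at most $\eta/2$, so
for real bounded $f$
\begin{equation}\label{eq:range}
  \inf f-\eta\|f\|_\infty\le\varphi_\epsilon*f\le\sup f+\eta\|f\|_\infty .
\end{equation}
Let $\mathcal K$ be the set of complex-valued $W\in L^\infty(\R)$ with $\re W\le E_0/4$ and
$|W|\le4\|U\|_\infty+E_0$.

\begin{lem}\label{lem:fix}
For $W\in\mathcal K$ and $E\in\mathbb D$ the equation
\begin{equation}\label{eq:fix}
  \varphi_\omega'*\m+\m^2+E-W=0
\end{equation}
has a solution $\m=\m[W]\in L^\infty(\R)$, holomorphic in $E$, with the following properties.
\begin{enumerate}
\item $|\m|\le A$ and $\im\m\ge\sqrt{E_0/2}$.
\item $\|\m[W]-\m[\widetilde W]\|_2\le\sqrt{2/E_0}\,\|W-\widetilde W\|_2$ for
$W,\widetilde W\in\mathcal K$.
\item Let $\Phi$ be holomorphic in the unit disc with $\Phi(0)=0$, and let $\Phi(\tau)W\in\mathcal K$
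for $|\tau|<1$. Then there is an expansion
\begin{equation}\label{eq:series}
  \m[\Phi(\tau)W]=\sum_{j=0}^\infty\tau^j\,\m_j[W],\qquad|\tau|<1,
\end{equation}
convergent in $L^\infty$, with $\m_0[W]=\i\sqrt E$. If $W$ has bandwidth $\epsilon$, then $\m_j[W]$ has
bandwidth $j\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
We iterate
\[
  \m^{(0)}=0,\qquad \m^{(l+1)}=\i\sqrt{\zeta_l},\qquad\zeta_l=E-W+\varphi_\omega'*\m^{(l)} .
\]
If $|\m^{(l)}|\le A$, then $|\varphi_\omega'*\m^{(l)}|\le E_0/8$. Hence $\re\zeta_l\ge E_0/2$ and
$|\zeta_l|\le A^2$, and $\m^{(l+1)}$ satisfies the bounds in (1). On the half-plane
$\re\zeta\ge E_0/2$ the square root has Lipschitz constant $(2E_0)^{-1/2}$, and
$2\omega(2E_0)^{-1/2}\le1/2$. So the iterates converge in $L^\infty$, uniformly in $W$ and $E$, to a
solution of \eqref{eq:fix}. They are holomorphic in $E$ and, in the situation of (3), in $\tau$. The
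same is then true for the limit. The Lipschitz bound also gives
\[
  \|\m^{(l+1)}[W]-\m^{(l+1)}[\widetilde W]\|_2\le(2E_0)^{-1/2}\|W-\widetilde W\|_2
  +\tfrac12\|\m^{(l)}[W]-\m^{(l)}[\widetilde W]\|_2 ,
\]
and (2) follows by induction and Fatou's lemma.

In (3) we have $\m[0]=\i\sqrt E$, and only the last assertion remains. Consider the
$L^\infty$-valued power series in $\tau$ whose $j$-th coefficient has bandwidth $j\epsilon$ for every
$j$. They form an algebra which contains $\Phi(\tau)W$ and is invariant under convolution with
$\varphi_\omega'$. The coefficient of order zero of such a series is a constant function. If this
constant has positive real part, the binomial series shows that the square root lies in the algebra
as well. Hence all iterates lie in it. By Cauchy's formula their Taylor coefficients converge in
$L^\infty$ to $\m_j[W]$.
\end{proof}

\subsection{Stabilisation}
The function $m=\varphi_\omega*\m[W]$ solves the true Riccati equation up to the error
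$m^2-\m[W]^2$. So we have to estimate the high frequencies of $\m[W]$. In the term of order $j$ we do
this by comparing the potential with a shape function of bandwidth about $1/j$, for which this term
has no high frequencies at all. Put $U_R=U\mathbf 1_{(R,\infty)}$.

\begin{lem}\label{lem:stab}
If \eqref{eq:weight} holds for some $c>0$, then uniformly in $\epsilon>0$
\begin{equation}
  \|U_R-\varphi_\epsilon*U_R\|_2\lesssim\e^{c/(2\sigma\epsilon)} .
\end{equation}
\end{lem}

\begin{proof}
The multiplier $1-\widehat\varphi(\xi/\epsilon)$ is bounded and vanishes for $|\xi|\le\sigma\epsilon$.
By Plancherel's theorem the estimate holds for $U$ in place of $U_R$. Moreover,
\[
  \big|\mathbf 1_{(R,\infty)}\,(\varphi_\epsilon*U)-\varphi_\epsilon*U_R\big|(x)
  \le\|U\|_\infty\int_{|t|\ge\epsilon|x-R|}|\varphi(t)|\,\d t ,
\]
and the right hand side has $L^2$-norm $\lesssim\epsilon^{-1/2}\lesssim\e^{c/(2\sigma\epsilon)}$.
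\end{proof}

\begin{lem}\label{lem:diag}
Assume (A1) and either (A2) or (A2'). Then there is a diagonaliser at every $E_0>U^*$.
\end{lem}

\begin{proof}
We keep the setting of Section~\ref{sec22}. The shape functions are
\[
  W_j=\varphi_{\epsilon_j}*U_R,\qquad \epsilon_j=\frac{\sigma\omega}{2j},\qquad j\ge1 .
\]
Note that $\sigma$ and $\omega$ do not depend on $R$ or $c$.

{\sl Step 1.} We choose $R>0$, a number $c$ for which \eqref{eq:weight} holds, a holomorphic function
$\Phi$ on the unit disc and a point $\tau_0$ such that
\begin{equation}\label{eq:choice}
  \Phi(0)=0,\qquad\Phi(\tau_0)=1,\qquad|\tau_0|\,\e^{c/(\sigma^2\omega)}<1,
\end{equation}
and such that $\Phi(\tau)W\in\mathcal K$ for $|\tau|<1$ and all $W\in\{U_R,W_1,W_2,\dots\}$.

Under (A2) we take $R$ with $U_R\le E_0/16$. By \eqref{eq:range} all these $W$ satisfy $W\le E_0/8$
and $|W|\le2\|U\|_\infty$. Let $\Omega$ be the disc with diameter $(-t_0,2)$, where
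$t_0=E_0/(8\|U\|_\infty+E_0)$. As $W$ is real, $tW\in\mathcal K$ for all $t\in\Omega$. Let $\Phi$ be a
M\"obius map of the unit disc onto $\Omega$ with $\Phi(0)=0$, and let $\tau_0=\Phi^{-1}(1)$. (This is
the classical Euler summation of a power series.) Finally we take $c$ so small that
\eqref{eq:choice} holds.

Under (A2') the number $c$ is given. We put $\tau_0=\frac12\e^{-c/(\sigma^2\omega)}$ and
$\Phi(\tau)=\tau/\tau_0$, and take $R$ with $\|U_R\|_\infty\le\tau_0E_0/8$. Then
$|\Phi(\tau)W|\le E_0/4$.

{\sl Step 2.} Let $\m=\m[U_R]$ and $m=\varphi_\omega*\m$. Property (D1) is clear. Property (D2) follows
from Lemma~\ref{lem:fix}(1) and \eqref{eq:range}, since $\eta A\le\sqrt{E_0}/16$.

Write $Pf=f-\varphi_\omega*f$. This operator is bounded on $L^2$ and $L^\infty$ and annihilates
functions of bandwidth $\sigma\omega/2$. By Lemma~\ref{lem:fix}(3) it annihilates $\m_0[U_R]$ and
$\m_j[W_j]$. Thus \eqref{eq:series} at $\tau=\tau_0$ gives
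\[
  \m-m=\sum_{j=1}^\infty\tau_0^j\,P\big(\m_j[U_R]-\m_j[W_j]\big).
\]
Cauchy's formula on circles of radius tending to $1$ and Lemma~\ref{lem:fix}(2) imply
\[
  \|\m_j[U_R]-\m_j[W_j]\|_2\le\sqrt{2/E_0}\,\sup|\Phi|\;\|U_R-W_j\|_2 .
\]
With Lemma~\ref{lem:stab} and \eqref{eq:choice} we obtain, uniformly in $E\in\mathbb D$,
\begin{equation}
  \|\m-m\|_2\lesssim\sum_{j=1}^\infty|\tau_0|^j\,\e^{cj/(\sigma^2\omega)}<\infty .
\end{equation}
By \eqref{eq:fix} the remainder on $\R_+$ equals $r=(m+\m)(m-\m)-U\mathbf 1_{(0,R]}-Z$. This proves
(D3).
\end{proof}

\subsection{Treatment near a single frequency}
If the potential decays sufficiently fast, one step is enough, and only frequencies close to
$2\sqrt{E_0}$ matter.

\begin{lem}\label{lem:L4}
Let $V=U+Z$ on $\R_+$ with real $U\in L^4(\R)$ and $Z\in\ell^2(L^1)$. If $\widehat U$ is square
integrable near $2k_0>0$, then there is a diagonaliser at $k_0^2$.
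\end{lem}

\begin{proof}
Since $U$ is real, $\widehat U$ is also square integrable near $-2k_0$. Take $\chi\in C_0^\infty(\R)$,
equal to $1$ near $-2k_0$, such that $\chi\widehat U=\widehat Y$ with $Y\in L^2$. For $k=\sqrt E$ in a
small closed disc around $k_0$ define $G_k$ by
\[
  \widehat G_k(\xi)=\frac{1-\chi(\xi)}{\i(\xi+2k)} .
\]
This is holomorphic in $k$ with values in $H^1(\R)$, so $G_k$ is holomorphic with values in
$L^1\cap L^2\subset L^{4/3}$. Hence $h=G_k*U$ is holomorphic with values in $L^4$ and in the space of
continuous functions vanishing at infinity. It satisfies $h'+2\i kh=U-Y$. Therefore $\i k+h$ has the
remainder $h^2-Y-Z$, which is bounded in $\ell^2(L^1)$. By compactness in $k$ there is an $R$ with
$|h|\le k_0/2$ for $x\ge R$. Let $\theta$ be smooth with $0\le\theta\le1$, $\theta=0$ for $x\le R$ and
$\theta=1$ for $x\ge R+1$. Then $m=\i k+\theta h$ satisfies (D1) and (D2). The cut-off changes the
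remainder only on $[0,R+1]$, by a function bounded in $L^1$, so (D3) holds too.
\end{proof}

\section{Spectral estimates}
\subsection{Lower bounds for the spectral density}
Let $\psi(x,E)$ be the solution which satisfies the boundary condition and defines $\mu$, normalised by
$\psi(0)^2+\psi'(0)^2=1$. Carmona's formula \cite{C} states that the measures
\begin{equation}\label{eq:Carmona}
  \d\mu_L(E)=\frac1\pi\,\frac{\d E}{\psi(L,E)^2+\psi'(L,E)^2}
\end{equation}
converge vaguely to $\mu$ as $L\to\infty$. We combine it with a semicontinuity argument as in
\cite{DK}.

\begin{lem}\label{lem:szego}
If \eqref{eq:logbound} holds on a compact interval $J$, then $\log\mu'\in L^1(J)$.
\end{lem}

\begin{proof}
Only $\log^-\mu'=\max(-\log\mu',0)$ needs an estimate. The density of $\mu_L$ is at least
$\pi^{-1}\|\mathcal E(L,E)\|^{-2}$, so $\int_J\log^-\mu_L'\,\d E\le C$. Divide $J$ into $2^l$ closed
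intervals $Q$ of equal length. Vague convergence gives $\mu(Q)\ge\limsup_L\mu_L(Q)$. Since $\log^-$ is
convex and non-increasing, Jensen's inequality yields
\[
  \sum_Q|Q|\log^-\frac{\mu(Q)}{|Q|}\le\liminf_{L\to\infty}\sum_Q|Q|\log^-\frac{\mu_L(Q)}{|Q|}\le C .
\]
As $l\to\infty$, the step functions $\mu(Q)/|Q|$ tend to $\mu'$ almost everywhere, and Fatou's lemma
applies.
\end{proof}

\subsection{The absolutely continuous spectrum}
To exclude energies below $U^*$ we use a theorem of Last--Simon \cite{LS} in the form that follows
from \cite{R}. If $V$ is uniformly locally integrable and $V(x_l+\cdot)\to W$ in
$L^1_{\mathrm{loc}}(\R)$ for some $x_l\to\infty$, then $\Sac$ is contained in the spectrum of
$-\d^2/\d x^2+W$ on $L^2(\R)$. We denote the latter by $\spec(W)$.

\begin{thm}\label{thm:main}
Assume (A1) and either (A2) or (A2'). Then for every boundary condition $\log\mu'$ is locally
integrable on $(U^*,\infty)$, and $\Sac=[U^*,\infty)$.
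\end{thm}

\begin{proof}
The first statement follows from Lemmata~\ref{lem:diag}, \ref{lem:crit} and~\ref{lem:szego}. It
implies $\Sac\supseteq[U^*,\infty)$.

For every $\epsilon>0$ the function $U-\varphi_\epsilon*U$ is square integrable and uniformly
continuous, so it tends to zero at infinity. Also $|(\varphi_\epsilon*U)'|\le2\epsilon\|U\|_\infty$.
Hence $U(x+t)-U(x)\to0$ as $x\to\infty$, locally uniformly in $t$. If $x_l\to\infty$ and
$U(x_l)\to U^*$, then $V(x_l+\cdot)$ tends to the constant $U^*$ in $L^1_{\mathrm{loc}}$. Thus
$\Sac\subseteq[U^*,\infty)$.
\end{proof}

\begin{cor}\label{cor:MNV}
Let $V=Z+U_1+\dots+U_n$ on $\R_+$ with real terms, where $Z\in\ell^2(L^1)$, each $U_j$ is bounded and
$U_j^{(j)}\in\ell^2(L^1)$. Then \eqref{eq:goal} holds with $U^*=\limsup_{x\to\infty}\sum_jU_j(x)$. In
particular, \eqref{eq:MNV} is true for every $n\ge1$.
\end{cor}

\begin{proof}
After a smooth cut-off near $x=0$, which only changes $Z$, we extend $U_j$ by zero to $\R$. Let
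$\varphi$ be a kernel as in Section~\ref{sec22}. The function $\varphi*U_j$ is bounded and uniformly
continuous, and its $j$-th derivative $\varphi*U_j^{(j)}$ lies in $L^2$. Since
$\e^{-c/|\xi|}\lesssim|\xi|^{2j}$, it satisfies (A2). Furthermore $U_j-\varphi*U_j=K_j*U_j^{(j)}$, where
$K_j$ is the $j$-fold primitive of $\delta_0-\varphi$ taken from $-\infty$. All moments of
$\delta_0-\varphi$ vanish, so $K_j$ is bounded and rapidly decreasing. Hence $U_j-\varphi*U_j$ is square
integrable and tends to zero. Theorem~\ref{thm:main} applies with $U=\sum_j\varphi*U_j$.
\end{proof}

\begin{thm}\label{thm:L4}
Let $V=U+Z$ on $\R_+$ with real $U\in L^4(\R)$ and $Z\in\ell^2(L^1)$. If $\widehat U$ is locally square
integrable on $(2k_1,2k_2)$, where $0\le k_1<k_2\le\infty$, then $\log\mu'$ is locally integrable on
$(k_1^2,k_2^2)$. In particular $\Sac\supseteq(k_1^2,k_2^2)$.
\end{thm}

\begin{proof}
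Combine Lemmata~\ref{lem:L4}, \ref{lem:crit} and~\ref{lem:szego}.
\end{proof}

\section{Examples and counter-examples}\label{sec4}
We begin with a potential which is admissible although it satisfies no condition of finite order. All
counter-examples then follow from one lemma on spectral gaps.

\subsection{An example of infinite order}
\begin{expl}
Let $U$ be smooth, zero for $x\le2$ and equal to $\cos(x/(\log x)^\beta)$ for $x\ge3$, where $\beta>1$.
No derivative of $U$ belongs to any $L^p$ with $p<\infty$. Split $U$ smoothly into pieces supported
where $x\approx2^l$. On such a piece the phase has derivative $O(l^{-\beta})$. If
$l\ge C\epsilon^{-1/\beta}$, two integrations by parts bound the Fourier transform of the piece by
$C2^{-l}|\xi|^{-2}$ for $|\xi|\ge\epsilon$. For the other pieces we use Plancherel's theorem. This gives
$\|\widehat U\|_{L^2(|\xi|\ge\epsilon)}\lesssim\exp(C\epsilon^{-1/\beta})$, and (A2) follows. Hence
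$\Sac=[1,\infty)$ for $V=U+Z$ and every $Z\in L^1+L^2$.
\end{expl}

\subsection{A lower estimate for the fundamental solution}
Let $V$ be bounded. For each boundary condition, $\psi(\cdot,E)$ and its derivative are polynomially
bounded for $\mu$-almost every $E$; see \cite[Section~C.5]{S} and \cite{LS}. Using two boundary
conditions we find that $\|\mathcal E(\cdot,E)\|$ is polynomially bounded for almost every $E\in\Sac$.

We violate this bound by keeping each energy in a gap of a comparison operator over a long distance.
Instability intervals are used for counter-examples in \cite[Section~4.3]{HW}, and slowly moving gaps
appear in Last--Lukic \cite{LL}. The next lemma is a version of the Combes--Thomas estimate \cite{CT}.

\begin{lem}\label{lem:gap}
Let $V$ be bounded and $E\in\R$. Suppose there are $x_j\to\infty$, $0<\ell_j\le x_j$,
$0<\delta_j\le1$ and real $W_j\in L^\infty(\R)$ such that
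\begin{equation}\label{eq:gap}
  \dist(E,\spec(W_j))\ge2\delta_j,\qquad
  |V-W_j|\le\delta_j\ \text{ for }|x-x_j|\le\ell_j,\qquad
  \frac{\delta_j\ell_j}{\log x_j}\to\infty .
\end{equation}
Then $\|\mathcal E(\cdot,E)\|$ is not polynomially bounded. Consequently, an interval consisting of such
energies meets $\Sac$ in a null set.
\end{lem}

\begin{proof}
Let $u\ne0$ solve $-u''+Vu=Eu$ and put $I(t)=\|u\|_{L^2(x_j-t,x_j+t)}$. For $1\le t\le\ell_j$ the
equation gives $\|u'\|_{L^2(x_j-t,x_j+t)}\lesssim I(t)$. Let $D\ge1$ and $t+D\le\ell_j$. Take a smooth
cut-off $\theta$ which equals $1$ for $|x-x_j|\le t$, vanishes for $|x-x_j|\ge t+D$ and satisfies
$|\theta'|+|\theta''|\lesssim1/D$. The first two conditions in \eqref{eq:gap} imply
\[
  \delta_jI(t)\le\delta_j\|\theta u\|_2\le\|-(\theta u)''+(V-E)\theta u\|_2
  =\|2\theta'u'+\theta''u\|_2\le\frac CD\,I(t+D)
\]
with $C\ge1$ independent of $j$. For $D=2C/\delta_j$ we get $I(t+D)\ge2I(t)$. Hence
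$I(\ell_j)\gtrsim\e^{c_1\delta_j\ell_j}I(1)$ with some $c_1>0$. If $\|\mathcal E\|=\|\mathcal E^{-1}\|$
were polynomially bounded, then $I(\ell_j)/I(1)$ would be bounded by a power of $x_j$. This
contradicts the third condition.
\end{proof}

\subsection{Optimality of the assumptions}
We need a lower bound for the gaps of a Mathieu operator with long period.

\begin{lem}\label{lem:mathieu}
Let $0<a\le K/10$ and $\gamma=5\sqrt K\log(6K/a)$. For all sufficiently small $\epsilon>0$ and every
$E\in[0,K]$ there is a $b\in[-4a,4a]$ with
\begin{equation}
  \dist\big(E,\spec(b+2a\cos\epsilon x)\big)\ge2\e^{-\gamma/\epsilon}.
\end{equation}
\end{lem}

\begin{proof}
For $|t|\le a$ let $J_t$ be the Jacobi matrix with off-diagonal entries $a$ and diagonal entries
$\epsilon^2(l-\frac12)^2$, $l\ge1$, where $t$ is added to the first one. In the bases
$\cos((l-\frac12)\epsilon x)$ and $\sin((l-\frac12)\epsilon x)$, the antiperiodic problem for the
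potential $2a\cos\epsilon x$ splits into $J_a$ and $J_{-a}$. The $n$-th eigenvalue $\lambda_n(t)$ of
$J_t$ is simple. If $(f_l)$ is the normalised real eigenvector, then
\[
  |\lambda_n(t)-\epsilon^2(n-\tfrac12)^2|\le3a,\qquad\frac{\d\lambda_n}{\d t}=f_1^2>0 .
\]
Rank one interlacing gives $\lambda_n(a)\le\lambda_{n+1}(-a)$. So $\lambda_n(-a)$ and $\lambda_n(a)$
are the antiperiodic eigenvalues with numbers $2n-1$ and $2n$. By Floquet theory \cite{MW} the open
interval between them is a spectral gap.

For small $\epsilon$ we can choose $n$ with $|\epsilon^2(n-\frac12)^2-E|\le a$. Then the gap lies in
$[E-4a,E+4a]$, and $\sum_l\epsilon^2(l-\frac12)^2f_l^2\le\lambda_n(t)+3a\le2K$. Hence the indices
$l\le l_0=2\sqrt K/\epsilon+\frac12$ carry at least half of $\sum_lf_l^2$. For these indices the
three-term recurrence gives $|f_l|\le(6K/a)^{l-1}|f_1|$. Therefore
$f_1^2\ge(2l_0)^{-1}(6K/a)^{-2l_0}$. Integrating over $t$, we see that the gap has length at least
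$al_0^{-1}(6K/a)^{-2l_0}$, which exceeds $4\e^{-\gamma/\epsilon}$ for small $\epsilon$. We choose $b$
such that $E-b$ is its centre.
\end{proof}

\begin{thm}\label{thm:sharp}
Let $w:(0,\infty)\to(0,1]$ be non-decreasing and put
\[
  \kappa=\limsup_{\xi\downarrow0}\ \xi\log\frac1{w(\xi)} .
\]
Consider the potentials $V=U|_{\R_+}$, where $U$ is real, bounded and uniformly continuous with
$\int_{\R\setminus\{0\}}|\widehat U(\xi)|^2w(|\xi|)\,\d\xi<\infty$.
\begin{enumerate}
\item All of them satisfy $\Sac=[U^*,\infty)$ if and only if $\kappa=0$.
\item All those tending to zero satisfy $\Sac=[0,\infty)$ if and only if $\kappa<\infty$. If
$\kappa=\infty$, one of them has no absolutely continuous spectrum.
\end{enumerate}
\end{thm}

\begin{proof}
If $\kappa=0$ we get \eqref{eq:weight} for all $c>0$, and if $\kappa<\infty$ for some $c>0$. So
Theorem~\ref{thm:main} gives sufficiency.

For necessity fix $\theta_1,\theta_2\in C_0^\infty(1,6)$ with $0\le\theta_1\le1$, $\theta_1=1$ on
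$[2,5]$, $|\theta_2|\le4$ and $\theta_2([3,4])=[-4,4]$. Let $a_j\le\min(1,K_j/10)$ be such that the
corresponding constants $\gamma_j$ of Lemma~\ref{lem:mathieu} satisfy $6\gamma_j<\kappa$. With
$\delta_j=\e^{-\gamma_j/\epsilon_j}$ and $L_j=\delta_j^{-3}$ we define
\begin{equation}
  U=\sum_{j=1}^\infty B_j,\qquad
  B_j(x)=2a_j\,\theta_1\Big(\frac x{L_j}\Big)\cos\epsilon_jx+a_j\,\theta_2\Big(\frac x{L_j}\Big).
\end{equation}
Plancherel's theorem, applied to $B_j$ for $|\xi|\le2\epsilon_j$ and to the derivatives of the two
cut-offs for $|\xi|>2\epsilon_j$, gives
\[
  \int|\widehat B_j(\xi)|^2w(|\xi|)\,\d\xi\lesssim
  \e^{3\gamma_j/\epsilon_j}w(2\epsilon_j)+\epsilon_j^{-2}\e^{-3\gamma_j/\epsilon_j}.
\]
Since $6\gamma_j<\kappa$, there are arbitrarily small $\epsilon_j$ for which the right hand side is at
most $4^{-j}$. We choose them successively such that, in addition, $L_{j+1}\ge6L_j$ and
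Lemma~\ref{lem:mathieu} applies. The $B_j$ then have disjoint supports, $|B_j|\le6a_j$, and $U$ belongs
to the class under consideration.

Let $E\in[0,K_j]$ for all large $j$, and let $b_j$ be given by Lemma~\ref{lem:mathieu}. Choose
$x_j\in[3L_j,4L_j]$ with $a_j\theta_2(x_j/L_j)=b_j$. Put $W_j=b_j+2a_j\cos\epsilon_jx$ and
$\ell_j=\delta_jL_j/\|\theta_2'\|_\infty$. Then \eqref{eq:gap} holds, because
$\delta_j\ell_j\approx L_j^{1/3}$.

If $\kappa>0$, we take $a_j=a$ and $K_j=10a$ with $a$ so small that $6\gamma_j<\kappa$. Then
$U^*\le6a$, but there is no absolutely continuous spectrum in $[0,10a]$. If $\kappa=\infty$, we take
$a_j=1/(10j)$ and $K_j=j$. Then $U$ tends to zero, and the essential spectrum $[0,\infty)$ carries no
absolutely continuous part.
\end{proof}

\begin{expl}[Counter-example, exponents above $4$]
For small $a$ the second gap of the potential $2a\cos x$ has centre $\lambda(a)=1+O(a^2)$ and length
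$2a^2+o(a^2)$, see \cite{LK}. By scaling, $W=2a\nu^2\cos\nu x$ with $\nu\ge1$ has a gap with centre
$\nu^2\lambda(a)$ and length at least $a^2$.

Let $a_j=2^{-j}$ and $\ell_j=j^2a_j^{-2}$. For each $j$ in turn, and each of the $O(a_j^{-2})$ values
$\nu^2\in[1,2]\cap\frac{a_j^2}{16}\mathbb Z$, we place a block
$2a_j\nu^2\theta_1((x-z)/\ell_j)\cos\nu x$ on the next free interval $[z,z+6\ell_j]$ of $\R_+$. Let $V$
be the sum of all blocks. Then
\[
  \|V\|_p^p\lesssim\sum_jj^2a_j^{p-4}<\infty\qquad\text{for all }p>4 .
\]
As $\nu\le\sqrt2$, the Fourier transform of a block has norm $O(\ell_j^{-2})$ in $L^2(|\xi|>2)$. These
norms are summable, so $\widehat V$ is square integrable on $(2,\infty)$.

For $E\in(1,2)$ and large $j$, one of the blocks has $|E-\nu^2\lambda(a_j)|\le a_j^2/4$. There
\eqref{eq:gap} holds with $x_j=z+3\ell_j$ and $\delta_j=a_j^2/8$, since $\log x_j\lesssim j$ and
$\delta_j\ell_j=j^2/8$. So there is no absolutely continuous spectrum in $(1,2)$, and
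Theorem~\ref{thm:L4} fails for every $L^p$ with $p>4$.
\end{expl}

\subsection{General backgrounds}
Finally we show that a background with absolutely continuous spectrum need not tolerate the
perturbations allowed in (A1). This time the gaps are provided by the background itself.

We use the following theorem of Sodin--Yuditskii \cite{SY}. Let $S\subseteq[0,\infty)$ be closed with
$0\in S$ and $|[0,\infty)\setminus S|<\infty$. Assume that $S$ is {\em homogeneous}, that is,
\begin{equation}\label{eq:hom}
  |S\cap[E-t,E+t]|\gtrsim t\qquad\text{for all }E\in S,\ t>0 .
\end{equation}
Then there is a real Bohr almost periodic potential $U$ with $\spec(U)=S$ which is reflectionless.
The latter means that its two half-line Weyl functions satisfy
$M_+(E+\i0)=-\overline{M_-(E+\i0)}$ almost everywhere on $S$. The boundary values of the Herglotz
function $M_++M_-$ cannot vanish on a set of positive measure. Hence $\im M_+(E+\i0)>0$ almost
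everywhere on $S$, and $\Sac=S$ for $V=U$. On the whole line the spectrum is even purely absolutely
continuous \cite{GY}.

\begin{thm}\label{thm:KLS}
There is a Bohr almost periodic potential $U$ with the following properties.
\begin{enumerate}
\item For $V=U$ the set $\Sac$ covers $[0,\infty)$ up to a set of finite measure.
\item For $V=U+(1+x)^{-\alpha}$ with any $0<\alpha<1$ there is no absolutely continuous spectrum.
\end{enumerate}
In particular, for every $p>1$ an $L^p$-perturbation can remove the whole absolutely continuous
spectrum of a bounded potential.
\end{thm}

\begin{proof}
{\sl Step 1.} In each interval $[n,n+1]$, $n\ge0$, we construct a Cantor set. In step $j\ge1$ we remove
from every remaining interval the open middle part of relative length $(n+j+1)^{-3}$. Let $S$ be the
union of these Cantor sets. The removed length is at most $\sum_{n,j}(n+j+1)^{-3}<\infty$.

We have $\sum_{j\ge1}(j+1)^{-3}<1/4$. So an interval remaining after $j$ steps has length between
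$\frac342^{-j}$ and $2^{-j}$, and at least three quarters of it belong to $S$. For $t<2$ we obtain
\eqref{eq:hom} from the remaining interval which contains $E$ and has $2^{-j}\le t<2^{1-j}$. For
$t\ge2$ we obtain it by counting the intervals $[n,n+1]$ in $[E,E+t]$. The potential $U$ associated
with $S$ satisfies (1).

{\sl Step 2.} Fix $E>0$. For small $t>0$ the interval $[E-2t,E-t]$ contains an interval of length
$\gtrsim t|\log t|^{-3}$ which is disjoint from $S$. This is clear if its middle third does not meet
$S$. Otherwise take a point of $S$ in the middle third and $j$ with $t/8<2^{-j}\le t/4$. The interval
remaining after $j$ steps which contains this point lies in $[E-2t,E-t]$, and the part removed from
it in the next step has the required length. Hence there are $b\in[t,2t]$ and
$\delta\approx t|\log t|^{-3}$ with
\[
  \dist\big(E,\spec(U+b)\big)=\dist(E-b,S)\ge2\delta .
\]

{\sl Step 3.} Let $Z(x)=(1+x)^{-\alpha}$ and define $x_0$ by $Z(x_0)=b$. Then $x_0\approx t^{-1/\alpha}$
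and $|Z'|\approx t/x_0$ on $[x_0/2,2x_0]$. Thus $|V-(U+b)|=|Z-b|\le\delta$ for $|x-x_0|\le\ell$, with
some $\ell\approx x_0|\log t|^{-3}$. Since $\alpha<1$,
\[
  \frac{\delta\ell}{\log x_0}\approx\frac{t^{1-1/\alpha}}{|\log t|^{7}}\to\infty,\qquad t\to0 .
\]
Lemma~\ref{lem:gap} applies along any sequence $t\to0$, so there is no absolutely continuous spectrum
in $(0,\infty)$. As $Z$ tends to zero, the essential spectrum of $H$ is contained in
$S\subseteq[0,\infty)$. This proves (2). For the last assertion take $1/p<\alpha<1$.
\end{proof}

\begin{rem}
Perturbations in $L^1$ preserve $\Sac$ by trace class scattering theory. The range $p>1$ in
Theorem~\ref{thm:KLS} is therefore optimal.
\end{rem}

\end{document}
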